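\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Competing contact processes]
{Competing contact processes: the smaller birth-to-death ratio can win}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82C22, 92D25}
\keywords{Multitype contact process, Neuhauser's conjecture, competitive exclusion, separation of time scales}

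\begin{abstract}
We show that the conjecture of Neuhauser (1992) on the multitype contact process with unequal death rates is false in every dimension and for every symmetric dispersal kernel of finite range: there are rates for which the type with the smaller ratio of birth rate to death rate drives the other type out. In our examples the winner is the type with the slower life cycle, except for the nearest-neighbor process on $\Z$, where it is the faster one.
\end{abstract}

\maketitle

\section{Introduction}

The multitype contact process is a lattice model of two species competing for vacant sites. It was introduced by Neuhauser \cite{Neu}, who proved that when the death rates are equal, the type with the larger birth rate eliminates the other. She conjectured that for unequal death rates the winner is the type with the larger ratio of birth rate to death rate. This is Problem 1 in Durrett's survey \cite{Dur09}. The guess is natural, since up to a change of time each type on its own depends only on this ratio. In this article we disprove the conjecture, by letting one type live on a much shorter time scale than the other.

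Let $d\ge1$, and let $p$ be a symmetric probability distribution on $\Z^d$ with $p(0)=0$ whose support is finite and generates $\Z^d$. In a configuration $\xi\in\{0,1,2\}^{\Z^d}$, the state $0$ stands for a vacant site. For $i=1,2$ put
\[
f_i(x,\xi):=\sum_{y\in\Z^d}p(y-x)\1_{\{\xi(y)=i\}}.
\]
The {\it multitype contact process} $\{\xi_t\}_{t\ge0}$ has, at each site $x$, the transitions
\[
0\to i\quad\text{at rate $\beta_if_i(x,\xi)$},\qquad i\to0\quad\text{at rate $\delta_i$},
\]
where $\beta_i,\delta_i>0$. We write
\[
\lambda_i:=\beta_i/\delta_i\qquad\text{and}\qquad r:=\delta_2/\delta_1.
\]
In the formulation of \cite{Dur09}, the conjecture says the following: if $\lambda_j>\lambda_i$ and the initial law is translation invariant with $\Pr(\xi_0(0)=j)>0$, then $\Pr(\xi_t(0)=i)\to0$.

We say that type $i$ {\it takes over} if both of the following hold.
\begin{itemize}
\item[(T1)] For every initial configuration with infinitely many sites of type $i$, almost surely there is $c>0$ such that for all large $t$ the other type is absent from $[-ct,ct]^d$ at time $t$.
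\item[(T2)] For every translation invariant initial law with $\Pr(\xi_0(0)=i)>0$, we have $\liminf_{t\to\infty}\Pr(\xi_t(0)=i)>0$.
\end{itemize}
The case $d=1$, $p(\pm1)=1/2$ is called the {\it nearest-neighbor line}.

\begin{theorem}\label{Thm:slow}
Suppose that $(d,p)$ is not the nearest-neighbor line. There exist constants $c_0,C_0>0$, depending only on $d$ and $p$, such that type $1$ takes over whenever
\[
\lambda_1\ge C_0,\qquad \lambda_2\le(1+c_0)\lambda_1\qquad\text{and}\qquad r\ge C_0\lambda_1.
\]
\end{theorem}

In the remaining case the conjecture fails in the opposite direction.

\begin{theorem}\label{Thm:fast}
On the nearest-neighbor line, for every large enough $\lambda_2$ there exist $\lambda_1>\lambda_2$ and $r_0$ such that type $2$ takes over whenever $r\ge r_0$.
\end{theorem}

For example, take the nearest-neighbor kernel on $\Z^2$ and
\[
\delta_1=1,\qquad\beta_1=C_0,\qquad\delta_2=C_0^2,\qquad\beta_2=(1+c_0)C_0^3.
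\]
Start from any product measure in which both types have constant positive densities. The conjecture predicts that type $1$ disappears. By Theorem \ref{Thm:slow}, type $1$ keeps a positive density and type $2$ disappears. We have not tried to compute the constants. We leave open which type is favored for moderate $r$, and whether the two types can coexist on an open set of rates.

The conjecture agrees with the mean-field equations
\[
\frac{du_i}{dt}=\delta_iu_i\big(\lambda_i(1-u_1-u_2)-1\big),\qquad i=1,2,
\]
in which $r$ has no influence on the winner. Neuhauser's proof follows ancestors backward in time, and it requires the two types to share their death marks. For equal death rates, Mountford, Barrios Pantoja and Valesin \cite{MBV} have obtained a complete convergence theorem. For unequal death rates, Stover \cite{Sto} has given a sufficient condition for survival of the type with the larger ratio. Chan and Durrett \cite{CD} have shown that an inferior competitor can persist, but in a model with two different dispersal kernels and with forest fires. The closest work to ours is the numerical study of the case $\lambda_1=\lambda_2$ by de Oliveira and Dickman \cite{OD}, who found an advantage for the slower type in small systems and in fluctuating environments. To our knowledge, the conjecture had been neither proved nor disproved for any kernel.

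The mechanism behind Theorem \ref{Thm:slow} is as follows. Let $\delta_1=1$, let $\zeta$ be the territory of type $2$, and let $n(x)$ be the $p$-fraction of the neighbors of $x$ that lie in $\zeta$. When a $1$ next to $\zeta$ dies, type $2$ takes the site at once. A site $x\in\zeta$ is vacant for a fraction of time close to $1/(\lambda_2n(x))$, so type $1$ captures it at rate close to $(\lambda_1/\lambda_2)(1-n(x))/n(x)$. If $\lambda_1=\lambda_2$, these two effects on the $p$-weighted {\it number of edges} inside $\zeta$ cancel exactly. However, when $r\gg\lambda_2$, two adjacent sites of type $2$ that are cut off from the rest die out before any neighbor of type $1$ does. Such pairs are cut off at a rate proportional to the size of the boundary of $\zeta$, and this loss outweighs a small advantage in the ratio. On the nearest-neighbor line nothing can be cut off. There the two types are tied to three orders in $1/\lambda_2$, and the fourth order favors the faster one.

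Our method takes one step from the scheme by which Tanaka and Tsunoda \cite{TT} proved rapid mixing for attractive Glauber-Exclusion processes. In a monotone system with a fast and a slow part, one replaces the fast part by its local equilibrium. Both proofs also iterate a contraction for a single monotone observable. Here the fast part is one of the species rather than a stirring, and the observable is a weighted edge count rather than a magnetization, so the estimates themselves are different. They are the contraction in Lemma \ref{Lem:contraction} and the {\it replacement lemma}, Lemma \ref{Lem:replacement}. We also use exponential weights as in \cite{GS,MS}, the usual correctors of averaging theory (see \cite{Kur}), and the block construction of \cite{BD}, with the argument of \cite{Dur92,CDP} for removing the losing type.

\begin{remark}
The order of the limits matters. If $r$ is fixed and $\lambda_1=\lambda_2\to\infty$, one formally obtains a two-state system in which $1\to2$ at rate $rf_2/(f_1+rf_2)$ and $2\to1$ at rate $rf_1/(f_1+rf_2)$. On a torus, let $e_i$ be the $p$-weighted number of edges with both ends of type $i$. A flip changes $re_2-e_1$ by $\pm(f_1+rf_2)$, so $re_2-e_1$ is a martingale. This limit is therefore exactly neutral for every $r$.
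\end{remark}

In Section \ref{Sec:main} we deduce both theorems from lemmas whose proofs come later. The contraction is proved in Section \ref{Sec:contraction} and the replacement lemma in Section \ref{Sec:replacement}. Section \ref{Sec:line} treats the nearest-neighbor line. Appendix \ref{Sec:A} contains the percolation argument, and Appendix \ref{Sec:B} the fourth-order expansion.

{\bf Notation}:
We choose the unit of time so that $\delta_1=1$. Two sites $x,y$ are neighbors if $p(y-x)>0$, and connectedness in $\Z^d$ refers to this graph. We write $|x|$ for the graph distance from $0$ to $x$, $B(L):=\{x:|x|\le L\}$, and $\|x\|$ for the maximum norm. Let $R:=\max\{\|x\|:p(x)>0\}$, and let $p_*$ be the smallest positive value of $p$. Positive constants $c,C$ may differ between occurrences.

\section{Proofs of Theorems \ref{Thm:slow} and \ref{Thm:fast}}\label{Sec:main}

\subsection{Monotone coupling}\label{Sec:monotone}

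We construct the process from independent Poisson marks. At each site $x$ there are $i$-deaths at rate $\delta_i$, which empty $x$ if it has type $i$. For each $y$ there are also $i$-arrows from $y$ to $x$ at rate $\beta_ip(y-x)$, which give $x$ the type $i$ if $x$ is vacant and $y$ has type $i$. An arrow counts as a mark at its target.

Order the states by $2<0<1$. Each mark acts as an increasing map on configurations, so processes built from the same marks stay ordered. They also stay ordered if we add $1$'s to the upper process, or $2$'s to the lower one, at arbitrary times. In particular, if type $1$ takes over, then it still does after $\lambda_2$ is decreased.

We say that type $i$ {\it admits an $(M,\rho)$-block} if there exist an integer $\ell\ge R$, a time $T>0$, a set $\Gc$ of configurations on $\Lambda:=[-M\ell,M\ell]^d$, and events $E_\eta$ $(\eta\in\Gc)$ determined by the marks in $\Lambda\times(0,T]$, with the following properties.
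\begin{itemize}
\item[(B1)] The constant configuration $i$ belongs to $\Gc$, and every $\eta\in\Gc$ has a site of type $i$.
\item[(B2)] $\Pr(E_\eta)\ge1-\rho$ for all $\eta\in\Gc$.
\item[(B3)] If $\xi_0=\eta$ on $\Lambda$ and $E_\eta$ occurs, then the other type is absent from $[0,\ell)^d$ throughout $[0,T]$, and $\xi_T(\ell z+\cdot)|_\Lambda\in\Gc$ for all $z\in\Z^d$ with $\|z\|\le2$.
\end{itemize}

\begin{lemma}\label{Lem:block}
For every integer $M\ge1$ there exists $\rho=\rho(d,M)>0$ such that a type which admits an $(M,\rho)$-block takes over.
\end{lemma}

\begin{lemma}\label{Lem:slow-block}
Suppose that $(d,p)$ is not the nearest-neighbor line. There exist $M$ and $c_0>0$ with the following property. For every $\rho>0$ there is $C_0$ such that type $1$ admits an $(M,\rho)$-block whenever $\lambda_1\ge C_0$, $\lambda_2=(1+c_0)\lambda_1$ and $r\ge C_0\lambda_1$.
\end{lemma}

\begin{lemma}\label{Lem:fast-block}
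On the nearest-neighbor line, for every large enough $\lambda_2$ there exists $\lambda_1>\lambda_2$ such that, for every $\rho>0$, type $2$ admits a $(7,\rho)$-block for all large enough $r$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{Thm:slow} and \ref{Thm:fast}]
Apply Lemmas \ref{Lem:slow-block} and \ref{Lem:fast-block} with the value of $\rho$ given by Lemma \ref{Lem:block}. In Theorem \ref{Thm:slow}, smaller values of $\lambda_2$ are covered by monotonicity.
\end{proof}

Lemma \ref{Lem:block} is proved in Appendix \ref{Sec:A} and Lemma \ref{Lem:fast-block} in Section \ref{Sec:line}. Until the end of Section \ref{Sec:replacement} we exclude the nearest-neighbor line.

\subsection{The averaged process}\label{Sec:averaged}

Fix an integer $a$ such that $|x|\le a\|x\|/2$ for all $x$. Put $M:=4aR$ and, for a large integer $\ell$, put $L:=a\ell$ and $\Lambda:=[-M\ell,M\ell]^d$. Then
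\begin{equation}\label{Eq:geometry}
[0,\ell)^d\subset B(L/2),\qquad \ell z+B(L)\subset B(2L)\ \text{ for $\|z\|\le2$},\qquad B(4L)\subset\Lambda.
\end{equation}

For $U\subset\Z^d$, a connected component of $U$ with at most two sites is called {\it dust}, and $\cl(U)$ denotes $U$ with its dust removed. The map $\cl$ is increasing. Every component of $\Lambda^c$ is infinite, because from any $x\notin\Lambda$ one can repeat a step that leads away from $\Lambda$. Let $\Sc$ be the finite family of sets $\zeta\supset\Lambda^c$ without dust. For $\zeta\in\Sc$ we write
\[
n(x)=n(x,\zeta):=\sum_{y\in\zeta}p(y-x),
\]
so that $n(x)\ge p_*$ for $x\in\zeta$. Given $\kappa\in[1/2,1]$, the {\it averaged process} $\{\zeta_t\}_{t\ge0}$ is the Markov chain on $\Sc$ with generator
\[
\Ac u(\zeta):=\sum_{x\notin\zeta,\ n(x)>0}\big[u(\zeta\cup\{x\})-u(\zeta)\big]
+\sum_{x\in\zeta\cap\Lambda}\kappa\,\frac{1-n(x)}{n(x)}\big[u(\cl(\zeta\setminus\{x\}))-u(\zeta)\big].
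\]
To construct it, give each $x\in\Lambda$ {\it up-marks} at rate $1$ and {\it down-marks} at rate $1/p_*$, the latter with labels uniform in $[0,1/p_*]$. An up-mark adds $x$ if $n(x)>0$. A down-mark replaces $\zeta$ by $\cl(\zeta\setminus\{x\})$ if $x\in\zeta$ and the label is less than $\kappa(1-n(x))/n(x)$.

These maps are increasing. This is clear for up-marks. Suppose that $\zeta\subset\zeta'$ and that a down-mark at $x$ acts on $\zeta'$. If $x\in\zeta$, then it also acts on $\zeta$, since $(1-n)/n$ is decreasing in $n$. If $x\notin\zeta$, then $\cl(\zeta'\setminus\{x\})\supset\cl(\zeta)=\zeta$.

For $0<\theta\le1$ let $w_x:=e^{-\theta|x|}$, and define the weighted edge count
\[
Z(\zeta):=\sum_{x,y\in\zeta}w_x\,p(y-x)=\sum_{x\in\zeta}w_xn(x).
\]

\begin{lemma}\label{Lem:contraction}
There exist $\theta,\gamma\in(0,1)$, $\kappa\in[1/2,1)$ and $C$, depending only on $d$ and $p$, such that for all large enough $L$ and every initial state $\zeta_0\in\Sc$,
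\begin{equation}\label{Eq:sup}
\E\sup_{t\le1}Z(\zeta_t)\le CZ(\zeta_0),
\end{equation}
and, if $0\notin\zeta_0$,
\begin{equation}\label{Eq:contraction}
\E Z(\zeta_1)\le(1-\gamma)Z(\zeta_0)+Ce^{-3\theta L}.
\end{equation}
\end{lemma}

We compare the averaged process with the {\it frozen process}. This is the multitype contact process started from $1$ on $B(L)$ and $2$ elsewhere, in which all sites outside $\Lambda$ are kept in state $2$. Let $U_t$ be its set of sites that are not of type $1$. Let $\Bc_T$ be the set of paths of subsets of $\Z^d$ that meet $B(L/2)$ at some time in $[0,T]$ or meet $B(2L)$ at time $T$.

\begin{lemma}[Replacement lemma]\label{Lem:replacement}
Fix $\kappa$, $L$ and $T_1$, and let $\zeta_0=\cl(B(L)^c)$. There exists $C$ such that for all $\lambda_2\ge1$, $\lambda_1=\kappa\lambda_2$, $r>0$ and $T\le T_1$, with $\e:=1/\lambda_1+\lambda_2/r$,
\begin{equation}\label{Eq:dust}
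\int_0^{T}\Pr(\text{$U_t$ has dust})\,dt\le C\e
\end{equation}
and
\begin{equation}\label{Eq:replacement}
\Pr\big(\{\cl(U_t)\}_{t\ge0}\in\Bc_T\big)\le\Pr\big(\{\zeta_t\}_{t\ge0}\in\Bc_T\big)+C\e.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Lem:slow-block}]
Take $\theta,\gamma,\kappa$ from Lemma \ref{Lem:contraction}, and let $c_0:=1/\kappa-1\in(0,1]$.

We first treat the averaged process from $\zeta_0=\cl(B(L)^c)$. For large $L$ we have $Z(\zeta_0)\le e^{-3\theta L/4}$. Let $\sigma$ be the first time at which $\zeta_t$ meets $B(L/2)$. Iterating \eqref{Eq:contraction} gives
\[
z_k:=\E[Z(\zeta_k);\sigma>k]\le(1-\gamma)^ke^{-3\theta L/4}+Ce^{-3\theta L},\qquad k=0,1,\dots.
\]
A set $\zeta\in\Sc$ that meets $B(s)$ has $Z(\zeta)\ge p_*e^{-\theta s}$. Put $T_0:=\lceil3\theta L/\gamma\rceil$. By \eqref{Eq:sup} and the Markov inequality, for all $T\in[T_0,T_0+1]$,
\[
\Pr(\{\zeta_t\}\in\Bc_T)\le Ce^{\theta L/2}\sum_{k=0}^{T_0}z_k+Ce^{2\theta L}z_{T_0}.
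\]
The right-hand side tends to $0$ as $L\to\infty$. Fix $L$ so that it is at most $\rho/2$.

We turn to the frozen process, and apply Lemma \ref{Lem:replacement} with $T_1=T_0+1$. By \eqref{Eq:dust}, we may choose $T\in[T_0,T_0+1]$ such that $U_T$ has dust with probability at most $C\e$. Deaths of type $1$ occur at total rate at most $|\Lambda|$. Hence, again by \eqref{Eq:dust}, the probability that a $1$ adjacent to dust dies during $[0,T]$ is at most $C\e$. Let $E$ be the event that neither of these things happens and that $\{\cl(U_t)\}\notin\Bc_T$. Since $\e\le3/C_0$, we have $\Pr(E)\ge1-\rho$ when $C_0$ is large.

On $E$, all sites of $B(2L)$ have type $1$ at time $T$. Suppose that $E$ occurs and that a $1$ at $x\in B(L/2)$ dies at a time $t\le T$. Then $x$ is adjacent neither to dust nor to $\cl(U_{t-})$, so all its neighbors have type $1$. While $x$ stays vacant it is itself dust, and none of these neighbors dies. Thus type $2$ does not enter $B(L/2)$ during $[0,T]$.

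Let $\Gc$ consist of the configurations equal to $1$ on $B(L)$, and let $E_\eta:=E$. A process started from such a configuration lies above the frozen process, so (B3) follows from \eqref{Eq:geometry}.
\end{proof}

\section{Proof of Lemma \ref{Lem:contraction}}\label{Sec:contraction}

In this section constants depend only on $d$ and $p$ unless indicated. In particular they are uniform in $\theta\in(0,1]$, $\kappa\in[1/2,1]$ and $L$. We call $x\in\zeta$ a {\it boundary site} if $n(x)<1$. The next lemma says that a pair can be cut off at every boundary site. It is the only place where the nearest-neighbor line has to be excluded.

\begin{lemma}\label{Lem:cut}
There exist $R_0$ and $c>0$ such that the following holds. If $x$ is a boundary site of $\zeta_0$ and $x+B(R_0)\subset\Lambda$, then with probability at least $c$ a two-site component containing $x$ is removed as dust during $[0,1]$.
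\end{lemma}

\begin{proof}
Choose $u$ with $p(u)>0$ and $\Z u\neq\Z^d$. Any vector in the support will do if $d\ge2$, and if $d=1$ we take one with $\|u\|\ge2$. Let $y\notin\zeta_0$ be a neighbor of $x$. Replacing $u$ by $-u$ if necessary, we may assume that
\[
y\notin F:=\{x,x+u,x+2u\}.
\]

The set $\Z^d\setminus F$ is connected. Indeed, every coset of $\Z u$ is connected, and removing $F$ affects only $x+\Z u$, which splits into two half-lines. If two cosets are joined by an edge, they are joined by all translates of that edge along $u$. So each half-line is attached to every coset adjacent to $x+\Z u$, and there is at least one such coset.

Hence there is a finite walk $y=y_0,y_1,\dots,y_m$ in $\Z^d\setminus F$ that visits every site outside $F$ adjacent to $F$. Up to translation there are finitely many choices of $(x,y,u)$. We may therefore assume that $m\le C$ and that the walk and $F$ lie in $x+B(R_0)$, for a fixed $R_0\ge2$.

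Consider the event that the marks in $(x+B(R_0))\times[0,1]$ are exactly the following, in this order:
\begin{itemize}
\item up-marks at $x+u$ and $x+2u$;
\item down-marks at $y_1,\dots,y_m$ and then at $x+2u$, all with labels less than $p_*/2$.
\end{itemize}
It has probability at least $c$. Initially $x$ belongs to a connected three-site subset of $\zeta_0$, which receives no down-mark before the two up-marks. So $F\subset\zeta$ after the up-marks. Being connected and of size three, $F$ then stays in $\zeta$ until the last mark.

A down-mark with label less than $p_*/2$ removes any boundary site. By induction, $y_k$ is outside $\zeta$ from the time of its mark onward. Thus $F$ is a component of $\zeta$ just before the last mark. That mark removes $x+2u$, and $\{x,x+u\}$ is removed as dust.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:contraction}]
Define the weighted boundary
\[
Y(\zeta):=\sum_{x\in\zeta}w_x(1-n(x))\le Z(\zeta)/p_*.
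\]
A boundary site $x$ contributes between $p_*w_x$ and $w_x$ to $Y$. A mark at $x$ can act only if $x$ or one of its neighbors is a boundary site. It then changes only sites within distance $2$ of $x$, and so changes $Y$ by at most $Cw_x$. Therefore $\Ac Y\le CY$, and
\begin{equation}\label{Eq:Y}
\E Y(\zeta_t)\le CY(\zeta_0)\qquad\text{for $t\le1$}.
\end{equation}

Adding or deleting the single site $x$ changes $Z$ by plus or minus
\[
m(x):=\sum_{y\in\zeta}p(y-x)(w_x+w_y).
\]
For neighbors $x,y$ we have $|w_y/w_x-1|\le2\theta$. By the symmetry of $p$,
\begin{equation}\label{Eq:up}
\sum_{x\notin\zeta}m(x)\le(2+2\theta)\sum_{y\in\zeta}w_y\sum_{x\notin\zeta}p(x-y)=(2+2\theta)Y(\zeta).
\end{equation}
This bounds the mean rate of increase of $Z$, so \eqref{Eq:sup} follows from \eqref{Eq:Y}.

Put $\e_L:=\sum_{|x|>4L-R_0}w_x$. For the deletions we have
\begin{equation}\label{Eq:down}
\sum_{x\in\zeta\cap\Lambda}\kappa\,\frac{1-n(x)}{n(x)}\,m(x)
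\ge\kappa(2-2\theta)\sum_{x\in\zeta\cap\Lambda}w_x(1-n(x))
\ge\kappa(2-2\theta)Y(\zeta)-2\e_L.
\end{equation}
Let $N$ be the additional decrease of $Z$ during $[0,1]$ caused by the removal of dust. When a two-site component containing $x$ is removed, $Z$ loses a term $w_xp(y-x)\ge p_*w_x$, and different sites $x$ give different terms. Lemma \ref{Lem:cut} therefore yields
\[
\E N\ge c\big(Y(\zeta_0)-\e_L\big).
\]
Combining this with \eqref{Eq:Y}, \eqref{Eq:up} and \eqref{Eq:down}, we obtain
\[
\E Z(\zeta_1)\le Z(\zeta_0)+\big[C(1-\kappa+\theta)-c\big]Y(\zeta_0)+C\e_L.
\]
Fix $\kappa<1$ and $\theta>0$ so that the bracket is at most $-c/2$. For large $L$ we then have $\e_L\le e^{-3\theta L}$.

It remains to bound $Z$ by $Y$ when $0\notin\zeta$. For $x\in\zeta$, a shortest path from $x$ to $0$ contains a boundary site $y$, and $w_x=w_ye^{-\theta|x-y|}$. Hence
\[
Z(\zeta)\le\sum_{x\in\zeta}w_x\le\frac{Y(\zeta)}{p_*}\sum_{z\in\Z^d}e^{-\theta|z|}=C_\theta Y(\zeta),
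\]
and \eqref{Eq:contraction} follows.
\end{proof}

\section{Replacement lemma: Proof of Lemma \ref{Lem:replacement}}\label{Sec:replacement}

Constants may now depend on $L$ and $T_1$, but not on $\lambda_1$, $\lambda_2$ or $r$. Write the generator of the frozen process as $\Lc_1+r\Lc_2$, where $\Lc_i$ describes deaths of type $i$ at rate $1$ and births of type $i$ at rate $\lambda_if_i$. The total birth rate of type $1$ is
\[
J(\xi):=\lambda_1\sum_{x\in\Lambda}f_1(x,\xi)\1_{\{\xi(x)=0\}}.
\]
Births of type $1$ outnumber its deaths by at most $|\Lambda|$, so
\begin{equation}\label{Eq:J}
\E\int_0^TJ(\xi_t)\,dt\le|\Lambda|(1+T)\le C.
\end{equation}

\begin{lemma}\label{Lem:average}
Let $\varphi(t,U)$ be continuously differentiable in $t$, with $|\varphi|\le C'$ and $|\partial_t\varphi|\le C'$, and let $|h(\xi)|\le1$. For every stopping time $\sigma\le T$,
\[
\Big|\E\int_0^\sigma\varphi(t,U_t)\,\Lc_2h(\xi_t)\,dt\Big|\le\frac{CC'}{r}.
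\]
\end{lemma}

\begin{proof}
The transitions of $\Lc_2$ do not change $U$, so $\Lc_2(\varphi h)=\varphi\Lc_2h$. Moreover $|(\partial_t+\Lc_1)(\varphi h)|\le CC'(1+J)$. Apply Dynkin's formula to $\varphi h$, use \eqref{Eq:J}, and divide by $r$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:replacement}]
We begin with \eqref{Eq:dust}. Fix a connected set $K\subset\Lambda$ with one or two sites. Let $\varphi$ be the indicator that $K$ is a component of $U$, and let $k(\xi)$ be the number of $2$'s in $K$. When $\varphi=1$, no $2$ can enter $K$ from outside, and
\[
\Lc_2\1_{\{k\ge1\}}=-\1_{\{k=1\}},\qquad
\Lc_2\1_{\{k=2\}}\le\lambda_2\1_{\{k=1\}}-2\cdot\1_{\{k=2\}}.
\]
Applying Lemma \ref{Lem:average} to these two functions in turn gives
\[
\E\int_0^T\varphi\1_{\{k=1\}}\,dt\le\frac Cr,\qquad
\E\int_0^T\varphi\1_{\{k=2\}}\,dt\le\frac{C\lambda_2}r.
\]
If $\varphi=1$ and $k=0$, then a vacant site has a neighbor of type $1$, so $J\ge\lambda_1p_*$. By \eqref{Eq:J}, the expected time spent in this case is at most $C/\lambda_1$. Summing over $K$ proves \eqref{Eq:dust}.

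For \eqref{Eq:replacement}, let $u(t,\zeta)$ be the probability that the averaged process started from $\zeta$ belongs to $\Bc_{T-t}$. This function is increasing in $\zeta$ by the monotonicity noted in Section \ref{Sec:averaged}, and $|\partial_tu|\le C$. It equals $1$ if $\zeta$ meets $B(L/2)$, and otherwise it satisfies $(\partial_t+\Ac)u=0$.

Put $\bar u(t,\xi):=u(t,\cl(U))$, and let $\sigma$ be the minimum of $T$ and the first time at which $\cl(U_t)$ meets $B(L/2)$. Since $\Lc_2\bar u=0$, Dynkin's formula gives
\begin{equation}\label{Eq:Duhamel}
\Pr(\{\cl(U_t)\}\in\Bc_T)-\Pr(\{\zeta_t\}\in\Bc_T)=\E\int_0^\sigma(\partial_t+\Lc_1)\bar u(t,\xi_t)\,dt.
\end{equation}
Births of type $1$ can only decrease $\bar u$, so the integrand is always at most $C$. By \eqref{Eq:dust}, the times at which $U_t$ has dust contribute at most $C\e$.

If $U$ has no dust and $x\in U\cap\Lambda$, write $n(x)=n(x,U)$ and put
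\[
\varphi_x(t,U):=\kappa\,\frac{1-n(x)}{n(x)}\big[u(t,U)-u(t,\cl(U\setminus\{x\}))\big]\ge0.
\]
In all other cases put $\varphi_x:=0$. Both $\varphi_x$ and $\partial_t\varphi_x$ are bounded by $C$ in absolute value.

Suppose that $t<\sigma$ and that $U$ has no dust. The deaths of type $1$ then contribute to $\Lc_1\bar u$ exactly the first sum in $\Ac u$. A vacant site $x$ receives type $1$ at rate $\lambda_1(1-n(x))=\kappa\lambda_2(1-n(x))$. Subtracting $(\partial_t+\Ac)u=0$, we find
\[
(\partial_t+\Lc_1)\bar u=\sum_{x\in\Lambda}\varphi_x\big[1-\lambda_2n(x)\1_{\{\xi(x)=0\}}\big].
\]
Let $h_x:=\1_{\{\xi(x)=2\}}$, so that $\Lc_2h_x=\lambda_2f_2(x,\xi)\1_{\{\xi(x)=0\}}-h_x$. Since $f_2(x,\xi)\le n(x)$, for $x\in U\cap\Lambda$ we have
\[
1-\lambda_2n(x)\1_{\{\xi(x)=0\}}\le\1_{\{\xi(x)=0\}}-\Lc_2h_x.
\]
Because $1-n(x)=f_1(x,\xi)$, the sum $\sum_x\varphi_x\1_{\{\xi(x)=0\}}$ is at most $CJ/\lambda_1$. By \eqref{Eq:J} it contributes at most $C/\lambda_1$ to \eqref{Eq:Duhamel}. By Lemma \ref{Lem:average}, the terms $\varphi_x\Lc_2h_x$ contribute at most $C/r$. This proves \eqref{Eq:replacement}.
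\end{proof}

\section{The nearest-neighbor line: Proof of Lemma \ref{Lem:fast-block}}\label{Sec:line}

Put $b:=\lambda_2/2$ and $b_1:=\lambda_1/2$. In this section and in Appendix \ref{Sec:B}, the {\it contact process} is the one-type nearest-neighbor process with death rate $1$ and birth rate $b$ onto each neighbor. In a region free of $1$'s, the $2$'s form a contact process in the {\it fast time} $rt$. We use its graphical representation and self-duality \cite[Part I]{Lig}; a {\it path} follows $2$-arrows and avoids $2$-deaths. Let $q(S)$ be the probability that the contact process on $\{1,2,\dots\}$ started from a finite set $S$ dies out, and let $V:=q(\{1\})$.

Suppose that the $1$'s lie to the left of the $2$'s, and call the rightmost $1$ the {\it wall}. By duality, for large $r$ the site next to the wall should be vacant for a fraction $V$ of the time. The $1$'s should then behave as the boundary modified contact process of Durrett and Schinazi \cite{DS}. We use a finite-state version of it, altered in favor of type $1$.

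The {\it wall chain} has a position $X\in\Z$ and a state $\omega\subset W:=\{1,2,3,4\}$. The site $X$ is occupied, the site $X-i$ $(i\in W)$ is vacant exactly when $i\in\omega$, and all sites up to $X-5$ are occupied. The transitions are the following.
\begin{itemize}
\item Each site $X-i$, $i\in W$, is emptied at rate $1$ and is refilled at rate $b_1$ from each occupied neighbor.
\item At rate $\alpha:=b_1V$ the site $X+1$ becomes occupied, and the wall advances by one.
\item At rate $1$ the site $X$ is emptied, and the wall retreats to the next occupied site, at distance $G(\omega)\le5$.
\end{itemize}
After each transition, all sites at distance at least $5$ behind the wall are declared occupied. The state $\omega=\emptyset$ can be reached from every state, so $\omega$ has a unique stationary law $\pi$. The speed of the wall is
\[
v:=\alpha-\E_\pi G.
\]

\begin{lemma}\label{Lem:speed}
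If $b_1=b$, then $v=-\frac{5}{192}b^{-4}+O(b^{-5})$ as $b\to\infty$.
\end{lemma}

The proof is given in Appendix \ref{Sec:B}. We also need a theorem of Durrett and Liu \cite{DL}: there is $c_*>0$ such that the contact process with $b=10$ on an interval of $n$ sites, started from full occupancy, survives until time $e^{c_*n}$ with probability tending to $1$ as $n\to\infty$. By monotonicity the same $c_*$ works for all $b\ge10$.

Fix $b\ge\max\{10,100/c_*\}$ so large that $v<0$ for $b_1=b$. Since $v$ is continuous in $b_1$, we can fix $b_1>b$ with $v<0$. Constants may depend on $b$ and $b_1$, and $o(1)$ refers to $r\to\infty$. Put
\[
\ell:=\lceil c_*^{-1}\log r\rceil,\qquad s:=r^{1/3},\qquad T:=3\ell/|v|,\qquad H:=[-\ell,\ell].
\]
The contact process on $H$ started from full occupancy survives until time $r^2$ with probability $1-o(1)$.

\begin{lemma}\label{Lem:vacancy}
Consider the contact process on $I=[1,n]$, and let $P^I_t$ be its semigroup. The following hold uniformly in $2\ell\le n\le12\ell$.
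\begin{itemize}
\item[(i)] With probability $1-o(1)$, the time interval $[0,s]$ contains a path from $1$ to $n$ and a path from $n$ to $1$.
\item[(ii)] For $f(\eta):=\1_{\{1\notin\eta\}}$ and every $\eta\subset I$,
\[
|P^I_sf(\eta)-V|\le\Pr(\text{the process started from $\eta$ is extinct at time $s$})+o(1).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Starting from any site, follow at each step the first arrow in a prescribed direction. This reaches the end of $I$ without meeting a death with probability at least $(b/(b+1))^n$. Given that it does, it takes time at most $n$ with probability at least $1/2$. So an attempt of duration $n$ succeeds with probability at least $\frac12e^{-12\ell/b}\ge r^{-1/6}$ for large $r$. There is room for $\lfloor s/n\rfloor$ attempts, which proves (i). For the same reason, with probability $1-o(1)$ the process started from $\{1\}$ has either died out or reached $n$ by time $s$.

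Now run the dual process backward from $(1,s)$. It dies out within time $s$ without reaching $n$ with probability $V+o(1)$, and in that case site $1$ is vacant at time $s$. Suppose instead that it reaches $n$ and that the process from $\eta$ survives until time $s$. A surviving path must then meet the path from $n$ to $(1,s)$, because all jumps have size one. So site $1$ is occupied at time $s$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:fast-block}]
Let $\rho'\in(0,1)$ be a small number, to be chosen at the end. Let $\Gc$ consist of the configurations with the following two properties:
\begin{itemize}
\item there is no $1$ in $[-2\ell,2\ell]$;
\item the contact process on $H$, started from the $2$'s in $H$, is extinct at time $r^{3/2}$ with probability at most $\rho'$.
\end{itemize}
Property (B1) holds for large $r$, and $\Gc$ is stable under lowering the configuration in the order $2<0<1$.

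Fix a configuration in $\Gc$, and replace it by $1$ outside $[-2\ell,2\ell]$. There is now a left wall $X_t$ and a right wall, and all $2$'s lie in the interval $I_t$ strictly between them. Run the process, keeping type $1$ at all sites at distance at least $5$ behind either wall. By Section \ref{Sec:monotone} this modified process lies above the true one, so it suffices to verify (B3) for it. Let $\sigma$ be the first time at which one of the walls is farther than $\ell/2$ from its predicted position $\mp(2\ell+1+|v|t)$. Before $\sigma\wedge T$, the interval $I_t$ contains $H$ and has at most $12\ell$ sites, and only marks in $[-7\ell,7\ell]$ are used.

The left wall and the vacancies $\omega_t$ behind it follow the rules of the wall chain, with one exception. The wall advances at rate $b_1f$ instead of $b_1V$, where $f$ is the indicator that $X_t+1$ is vacant. Since the wall chain is finite, there is a function $h(\omega)$ such that $X+h(\omega)$ has constant drift $v$ under that chain. Let $\Delta(\omega)$ be the increment of $X+h(\omega)$ when the wall advances. In the modified process, $X+h(\omega)$ has drift $v+b_1\Delta(\omega)(f-V)$.

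Let $\eta_t$ be the set of $2$'s, and define
\[
F_t:=X_t+h(\omega_t)+\frac{b_1}{r}\Delta(\omega_t)\int_0^sP^{I_t}_{t'}f(\eta_t)\,dt'.
\]
The last term is $O(s/r)$. Under the transitions of type $2$ its drift is $b_1\Delta(\omega)(P^I_sf-f)$. Transitions of type $1$ have bounded total rate. Hence the drift of $F_t$ is
\[
v+b_1\Delta(\omega_t)\big(P_s^{I_t}f(\eta_t)-V\big)+O(s/r).
\]
Before $\sigma\wedge T$, the predictable quadratic variation of $F_t$ grows at rate at most $C+Cr\ell(s/r)^2\le C$.

Let $\eta'_t$ be the contact process on $H$ built from the initial $2$'s in $H$ and the marks of type $2$. Before $\sigma\wedge T$ we have $\eta_t\supset\eta'_t$. So the extinction probability in Lemma \ref{Lem:vacancy}\,(ii) is at most the conditional probability that $\eta'$ dies out within $s$ further units of fast time. The mean of the latter is at most $\rho'$, because $rT+s\le r^{3/2}$. Doob's inequality now gives
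\[
\E\sup_{t\le\sigma\wedge T}|X_t-X_0-vt|\le C\sqrt\ell+C\ell(\rho'+o(1)).
\]
The right wall is treated in the same way, and we conclude that
\[
\Pr(\sigma\le T)\le C\rho'+o(1).
\]

On $\{\sigma>T\}$ there is no $1$ in $H$ during $[0,T]$. There is also no $1$ in $[-4\ell,4\ell]$ during the final window $[T-s/r,T]$. By the definition of $\Gc$ and Lemma \ref{Lem:vacancy}\,(i), with probability at least $1-\rho'-o(1)$ both of the following hold:
\begin{itemize}
\item there is a path $\Gamma$ in $H$ from an initial $2$ to time $T$;
\item during the final window, $[-3\ell,3\ell]$ is crossed by a path in each direction.
\end{itemize}
Assume all of these events, and let $\Gamma'$ be any path in $[-3\ell,3\ell]$ that lasts for the whole final window. If $\Gamma'$ does not meet $\Gamma$, then it stays on one side of $\Gamma$, and one of the two crossings meets first $\Gamma$ and then $\Gamma'$. In either case the endpoint of $\Gamma'$ has type $2$.

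Consequently, for $|z|\le2$, the set $\eta_T$ contains the contact process on $\ell z+H$ started from full occupancy at the beginning of the final window. That process survives for $s+r^{3/2}\le r^2$ units of fast time with probability $1-o(1)$. By the Markov property and the Markov inequality, its state at time $T$ satisfies the second condition in the definition of $\Gc$, translated by $\ell z$, with probability $1-o(1)$.

Thus (B3) holds on an event of probability at least $1-C\rho'-o(1)$ that is determined by the marks in $[-7\ell,7\ell]\times(0,T]$. Take $\rho'$ small and then $r$ large.
\end{proof}

\appendix

\section{A percolation argument: Proof of Lemma \ref{Lem:block}}\label{Sec:A}

The argument is of a standard kind (compare \cite{Dur92,CDP}), and we give it in the form that we need. Let $\N=\{0,1,\dots\}$, and call two points of $\Z^d\times\N$ {\it adjacent} if their distance in the maximum norm is at most $3$. Suppose that each point is open or closed. A point is {\it dirty} if it belongs to a finite connected set in which at least $1/16$ of the points are closed. Otherwise it is {\it clean}, and in particular open.

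\begin{lemma}\label{Lem:Peierls}
{\rm(i)} Let $n\ge2$ and $\|z\|\le n/2$. If $(0,0)$ and $(z,n)$ are clean, then there are open points $(z_k,k)$, $0\le k\le n$, with $z_0=0$, $z_n=z$ and $\|z_{k+1}-z_k\|\le2$.

{\rm(ii)} Suppose that every finite set $F$ is entirely closed with probability at most $\rho_1^{|F|}$, where $\rho_1$ is small enough in terms of $d$. Then for every point and every integer $k\ge0$, the probability that a path of dirty points leads from that point to distance at least $k$ is at most $\rho_1^{c(k+1)}$, where $c=c(d)>0$.
\end{lemma}

\begin{proof}
(i) Put $a:=\lfloor n/2\rfloor$ and $a':=n-a$. Choose $y_0=0,\dots,y_n=z-ae_1$ with $\|y_{k+1}-y_k\|\le1$. The map
\[
(i,j)\mapsto(y_{i+j}+ie_1,\ i+j)
\]
is injective on the rectangle $[0,a]\times[0,a']$. It sends horizontal, vertical and diagonal neighbors to adjacent points. It suffices to find an open path of east and north steps from $(0,0)$ to $(a,a')$ in the rectangle.

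Suppose that the set $D$ of points reached by such paths misses $(a,a')$. The edges between $D$ and the component of $(a,a')$ in its complement are crossed by a self-avoiding dual path. This dual path runs from the left or top side to the bottom or right side, with $D$ on its right. Let $m$ be its length. Since $0\le a'-a\le1$, the coordinate $i-j$ is larger at its end than at its start. So at least half of its steps go east or south. Each such step has a closed point on its left, and each point is counted at most twice. Hence the at most $2m$ points bordering the path include at least $m/4$ closed ones.

The bordering points can be joined to $(0,0)$ or to $(a,a')$ by at most $2m$ further points. This is clear if the dual path cuts off one of these corners, and if it connects opposite sides then $m\ge a'$. So one of the two corners is dirty, which is a contradiction.

(ii) For each point $\zeta_j$ of the path, choose a connected set that shows it to be dirty, and let $g_j$ be its size. This set lies in the cube of radius $3g_j$ around $\zeta_j$. Selecting these cubes greedily in decreasing order of size, we obtain disjoint cubes whose threefold enlargements cover the path. Among the enlargements, keep a self-avoiding chain of overlapping or adjacent cubes that leads from the first point of the path to the last.

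Let $g$ be the sum of the $g_j$ along this chain. Then $k+1\le Cg$. Joining the first point and the consecutive centers, and adding the chosen sets, we get a connected set of at most $Cg$ points. It contains the first point and at least $g/16$ closed points. There are at most $e^{Cg}$ choices for such a set together with a subset of it. So the probability is at most $\sum_{g\ge(k+1)/C}e^{Cg}\rho_1^{g/16}$, which gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:block}]
First let $\xi_0|_\Lambda\in\Gc$. Declare $(z,n)$ closed if $\eta:=\xi_{nT}(\ell z+\cdot)|_\Lambda$ belongs to $\Gc$ and the translate of $E_\eta$ by $(\ell z,nT)$ fails. Any finite set $F$ has a subset of at least $|F|/(2M+1)^d$ points whose space coordinates are congruent modulo $2M+1$. These points use disjoint families of marks. Conditioning on one time level after another, we obtain the hypothesis of Lemma \ref{Lem:Peierls}\,(ii) with $\rho_1=\rho^{1/(2M+1)^d}$. Choose $\rho$ so small that the lemma applies and $\rho_1^c\le1/4$. Each point is then dirty with probability at most $1/4$.

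Suppose that $(0,0)$ is clean, and let $(z,n)$ be a clean point with $n\ge2$ and $\|z\|\le n/2$. By Lemma \ref{Lem:Peierls}\,(i) and (B3), we have $\xi_{nT}(\ell z+\cdot)|_\Lambda\in\Gc$. Moreover the other type is absent from the {\it cell}
\[
(\ell z+[0,\ell)^d)\times[nT,(n+1)T].
\]

Now suppose that the other type is present in a cell $(z,n)$ with $\|z\|\le n/4$ and $n$ large. Trace the ancestry of one such particle back to time $0$. Since $\ell\ge R$, this gives a path of adjacent cells. Until this path has reached distance $n/10$ from $(z,n)$, it stays in the cone $\{(z',n'):\|z'\|\le n'/2\}$, and therefore consists of dirty points. By Lemma \ref{Lem:Peierls}\,(ii) and the Borel--Cantelli lemma, this happens for only finitely many $n$. So the conclusion of (T1) holds with probability at least $3/4$.

There is a local event of positive probability on which a single site of type $i$ fills the translate of $\Lambda$ around it by time $1$, whatever the other states are. Indeed, it suffices to prescribe the marks in a finite connected set containing this box: first deaths of the other type at every site, and then $i$-arrows along a spanning tree. Hence, if $\xi_0$ has infinitely many sites of type $i$, then almost surely some translate of $\Lambda$ is entirely of type $i$ at time $1$. So the conclusion of (T1) holds with probability at least $3/4$ from every such $\xi_0$. Almost surely, $\xi_t$ has infinitely many sites of type $i$ for all $t$. L\'evy's zero-one law therefore raises $3/4$ to $1$.

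Under the assumption of (T2), the box $\Lambda$ is entirely of type $i$ at time $1$ with positive probability. Given this event, for each $n\ge2$ both $(0,0)$ and $(0,n)$ are clean with probability at least $1/2$. In that case, by (B1), $\Lambda$ has a site of type $i$ at time $1+nT$. Translation invariance gives $\inf_{n\ge2}\Pr(\xi_{1+nT}(0)=i)>0$. A particle of type $i$ lives for a further time $T$ with probability $e^{-\delta_iT}$, and (T2) follows.
\end{proof}

\section{The speed of the wall: Proof of Lemma \ref{Lem:speed}}\label{Sec:B}

Here $b_1=b$ and $\e:=1/b$. We abbreviate sets by writing, for example, $134$ for $\{1,3,4\}$. For a finite set $S$ of positive integers, let $\partial S$ be the set of pairs $(i,j)$ with $i\in S$, $j\in\Z\setminus S$ and $|i-j|=1$. Let $\partial^+S$ consist of those pairs with $j\ge1$.

\subsection{The rate of advance}

Write $q(S)=\e^{|S|}Q_S$, so that $\alpha=Q_1$ and $Q_\emptyset=1$. We first check that each $Q_S$ stays bounded as $\e\to0$.

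Cut time into intervals of length $\e^{1/2}$. Call $(x,j)$ open if during the $j$-th interval there is an arrow from $x$ to $x+1$ and there is no death at either site. If such a site $x$ is occupied at the beginning of the interval, then $x$ and $x+1$ are occupied at its end. This defines a $1$-dependent oriented percolation in which points are closed with probability at most $3\e^{1/2}$. The standard contour estimate \cite[Section 10]{Dur84} says that when this probability is at most a small number $\rho$, the chance that $k$ consecutive sites start no infinite open path is at most $\rho^{ck}$. Hence $q(S)\le\e^{ck}$ for small $\e$ whenever $S$ contains $k$ consecutive sites, with an absolute constant $c>0$.

Given any $S$, take $k$ with $ck\ge|S|$. Run the process until it contains $k$ consecutive sites or $|S|$ deaths have occurred. Until then it consists of at most $2|S|$ intervals, each shorter than $k$. So the number of steps is bounded in terms of $S$, and each step is a death with conditional probability at most $C_S\e$. Extinction requires at least $|S|$ deaths. Therefore $q(S)\le C_S\e^{|S|}+\e^{ck}$, and $Q_S$ is bounded.

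Conditioning on the first jump gives, for $S\neq\emptyset$,
\begin{equation}\label{Eq:Q}
\big(|\partial^+S|+\e|S|\big)Q_S=\sum_{i\in S}Q_{S\setminus\{i\}}+\e\sum_{(i,j)\in\partial^+S}Q_{S\cup\{j\}}.
\end{equation}
By induction on the order, and within each order on $|S|$, every $Q_S$ has an asymptotic expansion $\sum_kQ_S^{(k)}\e^k$, whose coefficients are determined by \eqref{Eq:Q}.

The leading coefficient $Q_S^{(0)}$ is a product over the maximal intervals of $S$. An interval of length $1,2,3,4$ that does not contain $1$ contributes, respectively,
\begin{equation}\label{Eq:bulk}
\tfrac12,\quad\tfrac12,\quad\tfrac58,\quad\tfrac78.
\end{equation}
The intervals $[1,k]$, $k=1,\dots,5$, contribute $1,\frac32,\frac52,\frac{35}8,\frac{63}8$. The further coefficients that we need are the following.
\[
\renewcommand{\arraystretch}{1.4}
\setlength{\arraycolsep}{3.5pt}
\begin{array}{c|ccccccccccccccc}
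S&1&2&3&4&12&13&23&14&24&34&123&124&134&234&1234\\\hline
Q_S^{(1)}&\frac12&\frac34&\frac14&\frac14&\frac34&\frac74&\frac{25}{16}&\frac12&\frac{11}{16}&\frac38&\frac{15}{16}&\frac{49}{16}&\frac72&3&\frac78\\
Q_S^{(2)}&\frac14&\frac{25}{32}&\frac{27}{32}&&\frac{15}{32}&\frac{95}{96}&\frac{39}{32}&&&&\frac{71}{96}&&&&\\
Q_S^{(3)}&\frac7{32}&\frac{29}{64}&&&\frac{91}{192}&&&&&&&&&&\\
Q_S^{(4)}&\frac{49}{192}&&&&&&&&&&&&&&
\end{array}
\]
Reading row by row, each entry follows from earlier ones by a single use of \eqref{Eq:Q}. For instance, $(3+2\e)Q_{13}=Q_1+Q_3+\e(2Q_{123}+Q_{134})$ gives
\[
3Q_{13}^{(2)}+\tfrac72=\tfrac14+\tfrac{27}{32}+\tfrac{15}8+\tfrac72.
\]
We conclude that
\begin{equation}\label{Eq:alpha}
\alpha=1+\tfrac12\e+\tfrac14\e^2+\tfrac7{32}\e^3+\tfrac{49}{192}\e^4+O(\e^5).
\end{equation}

\subsection{The mean retreat}

Write $\pi(S\subset\omega)=\e^{|S|}P_S$. Then $P_\emptyset=1$, and $P_S=0$ unless $S\subset W$. Stationarity of $\pi$, applied to the function $\1_{\{S\subset\omega\}}$, gives for $\emptyset\ne S\subset W$
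\begin{align}\label{Eq:P}
\big(|\partial S|+\e(|S|+\alpha+1)\big)P_S
&=\sum_{i\in S}P_{S\setminus\{i\}}+\e\sum_{(i,j)\in\partial S}P_{S\cup\{j\}}+\e\alpha P_{S-1}\\
&\qquad+\sum_{g=1}^{4}\e^{g}\big(P_{[1,g-1]\cup(S+g)}-\e P_{[1,g]\cup(S+g)}\big).\notag
\end{align}
Here $S-1$ and $S+g$ are translates of $S$. They come from an advance of the wall and from a retreat by $g$, respectively.

This is a finite linear system. At $\e=0$ it is triangular with nonzero diagonal, so its solution is analytic in $(\e,\alpha)$ near $(0,1)$. We substitute \eqref{Eq:alpha} and expand in $\e$. The leading coefficient $P_S^{(0)}$ is the product of the values \eqref{Eq:bulk} over all maximal intervals of $S$. The further coefficients that we need, again computed row by row, are the following.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccccc}
S&1&2&3&12&13&23&123\\\hline
P_S^{(1)}&-\frac14&\frac14&\frac14&-\frac7{16}&\frac3{16}&\frac38&-\frac34\\
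P_S^{(2)}&\frac1{32}&-\frac{13}{32}&&\frac3{16}&&&\\
P_S^{(3)}&-\frac1{32}&&&&&&
\end{array}
\]
For instance, \eqref{Eq:P} for $S=\{1\}$ reads
\[
(2+\e(2+\alpha))P_1=1+\e(P_{12}+P_2)+\e^2(P_{13}-P_{12})+\e^3(P_{124}-P_{123})-\e^4P_{1234},
\]
and comparing the coefficients of $\e^3$ gives $2P_1^{(3)}+\frac3{32}=\frac1{32}$.

Since $G>k$ exactly when $[1,k]\subset\omega$, we obtain
\begin{align*}
\E_\pi G&=1+\e P_1+\e^2P_{12}+\e^3P_{123}+\e^4P_{1234}\\
&=1+\tfrac12\e+\tfrac14\e^2+\tfrac7{32}\e^3+\big(-\tfrac1{32}+\tfrac3{16}-\tfrac34+\tfrac78\big)\e^4+O(\e^5).
\end{align*}
The coefficient of $\e^4$ is $\frac{54}{192}$. Subtracting from \eqref{Eq:alpha} gives $v=-\frac5{192}\e^4+O(\e^5)$, which proves Lemma \ref{Lem:speed}.
\qed

\end{document}
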